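\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{question}[theorem]{Question}

\newcommand{\eps}{\varepsilon}
\newcommand{\OPT}{\mathrm{OPT}}
\newcommand{\poly}{\mathrm{poly}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cA}{\mathcal{A}}

\title{Light Spanners and Near-Optimal Approximation Schemes\\ in Planar Domains via Round Decompositions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We determine, up to logarithmic factors, the price of accuracy $1+\eps$ for spanners, tours and Steiner trees in planar domains.

We show that every set of terminals in an edge-weighted planar graph, a polygonal domain or a polyhedral terrain has a Steiner $(1+\eps)$-spanner of lightness $O(\eps^{-1}\log^2\eps^{-1})$. The classical bound is $O(\eps^{-4})$ (STOC 2006). We also prove that lightness $\Omega(\eps^{-1}\log\eps^{-1})$ is sometimes necessary. This separates planar metrics from the Euclidean plane, where the answer is $\Theta(\eps^{-1})$.

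We then give deterministic $(1+\eps)$-approximation algorithms for TSP, Subset TSP and Steiner Tree in edge-weighted planar graphs that run in time $2^{O(\eps^{-1}\log^2\eps^{-1})}n^{O(1)}$. The known efficient schemes have exponent $\eps^{-2}$ for TSP and higher powers of $1/\eps$ for the other two problems. Under Gap-ETH our exponent is optimal up to logarithmic factors.

Both upper bounds come from one structure theorem, in which $\eps$ does not appear. Every tree in a plane graph extends to a subgraph of at most four times its weight in which no face can be crossed more than $40$ times faster than it can be walked around.
\end{abstract}

\section{Introduction}

Let $K$ be a finite set of \emph{terminals} in a metric space. A \emph{Steiner $t$-spanner} of $K$ is a graph on a superset of $K$, with edges weighted by the metric, that preserves all distances between terminals within a factor $t$. Its two main costs are its number of edges and its \emph{lightness}, which is its weight divided by the weight of a minimum Steiner tree of $K$.

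\paragraph{Planar Domains.}
Bhore, Keszegh, Kupavskii, Le, Louvet, P\'alv\"olgyi and T\'oth~\cite{BKK25} studied the number of edges in polygonal domains, on polyhedral terrains and in planar graphs. They constructed Steiner $(1+\eps)$-spanners with $|K|/\eps$ edges, up to factors logarithmic in $1/\eps$ and a very slowly growing function of $|K|$. They also showed that the three settings give the same finite metrics: the geodesics between the terminals form a planar graph drawn in the domain. We therefore work with planar graphs throughout. Replacing each edge of a Steiner spanner by a shortest path does not increase its weight, so a light Steiner spanner may be taken to be a subgraph, also called a \emph{subset spanner}.

\paragraph{Light Spanners.}
Lightness is understood in two special cases. If every vertex of the planar graph is a terminal, lightness $O(1/\eps)$ suffices~\cite{ADD93}. For points in the Euclidean plane, Bhore and T\'oth~\cite{BT22} proved that the optimal lightness is $\Theta(1/\eps)$. For arbitrary terminals in a planar graph, Klein~\cite{Klein06} obtained $O(\eps^{-4})$.

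The general reductions from lightness to sparsity~\cite{Le20,LS23} lose a factor of $1/\eps$. Starting from~\cite{BKK25} they can give about $\eps^{-2}$ at best. No sparsity bound can take them below $\eps^{-3/2}$, because $\Omega(|K|/\sqrt\eps)$ edges are needed already in the Euclidean plane~\cite{BT22}.

\begin{question}\label{q:light}
Do all planar domains have Steiner spanners as light as those of the Euclidean plane?
\end{question}

The answer is yes up to logarithmic factors, and one logarithmic factor is unavoidable.

\begin{theorem}\label{thm:light}
Let $\eps\in(0,1/2]$.
\begin{enumerate}
\item Every set of terminals in an edge-weighted planar graph has a subset $(1+\eps)$-spanner of lightness $O(\eps^{-1}\log^2\eps^{-1})$, computable in polynomial time. Consequently, Steiner spanners of this lightness exist in all polygonal domains and polyhedral terrains.
\item There is an edge-weighted planar graph with a set of terminals for which every Steiner $(1+\eps)$-spanner has lightness $\Omega(\eps^{-1}\log\eps^{-1})$.
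\end{enumerate}
\end{theorem}

\paragraph{Approximation Schemes.}
Light spanners in planar graphs have been studied above all as a tool for approximation schemes. In \emph{Subset TSP} we seek a shortest closed walk through all terminals, and \emph{TSP} is the case in which every vertex is a terminal. In \emph{Steiner Tree} we seek a lightest connected subgraph containing the terminals.

Klein's framework~\cite{Klein08} turns a subgraph of weight $\lambda\cdot\OPT$ that contains a near-optimal solution into a scheme whose running time depends on $\eps$ as $2^{O(\lambda/\eps)}$. This gives $2^{O(1/\eps^2)}$ for TSP~\cite{Klein08} and $2^{O(1/\eps^5)}$ for Subset TSP~\cite{Klein06}. For Steiner Tree, Borradaile, Klein and Mathieu~\cite{BKM09} obtained $2^{\poly(1/\eps)}$ with a polynomial of higher degree.

The known lower bounds have an exponent that is only linear in $1/\eps$~\cite{Marx07,KNW21}. Matching algorithms are known for TSP in \emph{unweighted} planar graphs~\cite{Klein08} and for both problems in the Euclidean plane~\cite{KNW21}. Better spanners alone cannot close the gap, since even lightness $1/\eps$ leads to the exponent $1/\eps^2$.

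\begin{question}\label{q:ptas}
Do tours and Steiner trees in weighted planar graphs have approximation schemes whose exponent is nearly linear in $1/\eps$?
\end{question}

Our main theorem answers this question positively.

\begin{theorem}\label{thm:ptas}
Let $\eps\in(0,1/2]$. In an edge-weighted planar graph with $n$ vertices, a $(1+\eps)$-approximation for Subset TSP (and so for TSP) or for Steiner Tree can be computed deterministically in time $2^{O(\eps^{-1}\log^2\eps^{-1})}\,n^{O(1)}$.
\end{theorem}

To our knowledge, no efficient scheme with exponent $o(\eps^{-2})$ was known for any of the three problems. Section~\ref{sec:lb-time} explains why the exponent cannot be improved by more than logarithmic factors. Two gaps remain: a factor $\log\eps^{-1}$ in Theorem~\ref{thm:light}, and a factor $\log^2\eps^{-1}$ in the exponent of Theorem~\ref{thm:ptas}. Also, our running time is polynomial in $n$, whereas the schemes of~\cite{Klein06,Klein08,BKM09} are nearly linear in $n$.

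\subsection{Key Techniques}

\paragraph{Round Decompositions.}
Let $G$ be a connected plane graph with positive edge weights $w$. Let $M$ be a connected subgraph with at least one edge, and let $f$ be a face of $M$. Cutting $G$ open along the facial walk of $f$ gives a plane graph $D_f$, the \emph{disk} of $f$. It consists of the part of $G$ drawn inside $f$ together with a simple outer cycle $C_f$. The cycle has one vertex, called a \emph{corner}, for each visit of the walk to a vertex of $M$, and one edge for each step of the walk.

We write $|P|$ for the length of a path or cycle, so that $\sum_f|C_f|=2w(M)$. The face $f$ is \emph{$\kappa$-round} if
\[
d_{C_f}(x,y)\le\kappa\cdot d_{D_f}(x,y)\qquad\text{for all corners }x,y.
\]

\begin{theorem}\label{thm:round}
Given a tree $T\subseteq G$ with at least one edge, we can compute in polynomial time a connected subgraph $M\supseteq T$ such that $w(M)\le4w(T)$ and every face of $M$ is $40$-round.
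\end{theorem}

The construction cuts off strips and then divides them by columns, as in Klein's spanner~\cite{Klein06} and the mortar graph of~\cite{BKM09}. Those decompositions make the sides of each face $(1+\eps)$-approximate shortest paths, and they pay a factor $1/\eps$ in weight for it. We give up that accuracy, and choose the columns so that the \emph{entire} boundary of each face is a constant-stretch route. Theorem~\ref{thm:round} can be seen as a graph counterpart of Jones's decomposition of a domain with rectifiable boundary into Lipschitz domains~\cite{Jones90}.

\paragraph{Light Spanners: Proof of Theorem~\ref{thm:light}.}
By the Monge inequality, the amount that a shortest path saves over a boundary arc is the total mass of a nonnegative measure on the sub-arcs. Such representations are classical~\cite{CF98} and have been used to compress planar metrics~\cite{AGMW18}. We show that adding shortest paths for a family of arcs recovers all the mass that these arcs cover. Building a spanner thus becomes a covering problem in two dimensions, which a range tree~\cite{Bentley79} solves. For the lower bound we reweight an arrangement of segments and apply Hardy's inequality.

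\paragraph{Approximation Schemes: Proof of Theorem~\ref{thm:ptas}.}
We apply the contraction step of~\cite{Klein08}, a dual form of Baker's layering~\cite{Baker94}, to $M$ instead of to a spanner. As $w(M)=O(\OPT)$, the resulting separators pass through only $O(1/\eps)$ faces.

The main point is that a near-optimal solution needs to be tracked at only $O(\log\eps^{-1})$ places in each of these faces. Near a boundary arc $I$ of a round face, the small pieces of an optimal solution have total size $O(|I|)$, because otherwise we would buy $I$ instead. This is a Carleson packing condition. As in the John--Nirenberg inequality~\cite{JN61}, it forces the total size of the pieces at nesting depth $j$ to decay exponentially in $j$. The pieces deeper than $O(\log\eps^{-1})$ can therefore be rerouted along the boundary.

As in Arora's scheme~\cite{Arora98}, the dynamic program then selects a few active portals from a larger set. For Steiner Tree, the portals come from a sparsification theorem of Pilipczuk, Pilipczuk, Sankowski and van Leeuwen~\cite{PPSV18}, stated as Theorem~\ref{thm:ppsv}.

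\subsection{Further Related Work}

The first approximation scheme for weighted planar TSP ran in time $n^{O(1/\eps^2)}$~\cite{AGK98}. Le~\cite{Le26} recently embedded planar graphs into graphs of treewidth $O(\eps^{-1}\log n)$. Dynamic programming over such an embedding puts $1/\eps$ in the exponent of $n$, while in Theorem~\ref{thm:ptas} the exponent of $n$ is an absolute constant. Subset spanners of lightness $\poly(1/\eps)$ also exist in minor-free graphs~\cite{CFKL20}. Noncrossing Steiner spanners of nearly optimal sparsity in the Euclidean plane are constructed in~\cite{BKM26}.

\section{Round Decompositions}\label{sec:round}

In this section we prove Theorem~\ref{thm:round}. We start with $M=T$. It has a single face, of perimeter $2w(T)$, which we declare \emph{open}.

\subsection{Strips}

Take an open face with disk $D$ and boundary $C$. Call a subpath $S$ of $C$ with distinct ends $x,y$ \emph{slack} if $|S|>2d_D(x,y)$. If there is no slack path, the face is $2$-round and we close it.

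Otherwise let $S$ be an inclusion-minimal slack path, and add to $M$ a shortest $x$--$y$ path $N$ of $D$. The path $N$ avoids the interior of $S$. Indeed, an interior vertex of $S$ on $N$ would split $S$ into two paths, one of which is slack. So $S\cup N$ is a simple cycle that bounds a new face, which we call a \emph{strip}. The other new faces are open, and their total perimeter is at most $|C|-|S|+|N|$.

Every step closes a face or creates a strip, and each of these contains its own face of $G$. Hence the process ends after polynomially many steps. Creating a strip lowers the total open perimeter by at least $|S|-|N|$, which exceeds both $|N|$ and $|S|/2$. Summing over the strips,
\begin{equation}\label{eq:strips}
\sum|N|\le2w(T)\qquad\text{and}\qquad\sum|S|\le4w(T).
\end{equation}

\subsection{Columns}

Fix a strip with sides $S$ and $N$, and let $d$ denote distance in its disk. The side $N$ is a shortest path. For vertices $u,v$ of $S$, write $|uv|$ for their distance along $S$. By the minimality of $S$,
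\begin{equation}\label{eq:south}
|uv|\le2d(u,v)\qquad\text{unless $u$ and $v$ are the two ends of $S$.}
\end{equation}

Let $\omega(u)=d(u,N)$. Call a vertex $c$ of $S$ \emph{good} if
\[
\omega(c)\le\omega(u)+|cu|/8\qquad\text{for every vertex $u$ of $S$.}
\]
The ends of $S$ are good, and we \emph{select} them. We keep selecting good vertices for as long as we can maintain
\begin{equation}\label{eq:spacing}
|cc'|\ge4\bigl(\omega(c)+\omega(c')\bigr)\qquad\text{for all consecutive selected vertices }c,c'.
\end{equation}
By summation, \eqref{eq:spacing} holds for any two distinct selected vertices. The \emph{column} of a selected vertex $c$ is a shortest path from $c$ to $N$. We add all columns to $M$.

By~\eqref{eq:spacing}, the columns of the strip have total weight at most $|S|/8$. Together with~\eqref{eq:strips}, this gives $w(M)\le(1+2+\frac12)w(T)\le4w(T)$.

A column meets $S$ only at its first vertex $c$. A second such vertex $u$ would satisfy $\omega(u)=\omega(c)-d(c,u)\le\omega(c)-|cu|/2$, although $c$ is good. The columns are also pairwise disjoint, by~\eqref{eq:south} and~\eqref{eq:spacing}. So they divide the strip into faces, each bounded by a simple cycle made of a subpath of $S$, a subpath of $N$ and two columns. The first and last columns are single vertices. Let $B$ be one of these cycles.

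\begin{lemma}\label{lem:reach}
Every vertex $u$ of $B$ can reach $N$ by a path in $B$ of length at most $19\,\omega(u)$.
\end{lemma}

\begin{proof}
This is clear if $u$ lies on $N$ or on a column, so let $u\in S$. Choose a vertex $u^*$ of $S$ that minimizes $\omega(u^*)+|uu^*|/8$. The minimum is at most $\omega(u)$, and $u^*$ is good by the triangle inequality.

We claim that some selected vertex $c$ satisfies $|u^*c|\le16\,\omega(u^*)$. If $u^*$ is selected, take $c=u^*$. Otherwise, selecting $u^*$ would violate~\eqref{eq:spacing} with some selected $c$. Since $c$ is good,
\[
|u^*c|<4\bigl(\omega(u^*)+\omega(c)\bigr)\le8\,\omega(u^*)+|u^*c|/2,
\]
which proves the claim.

It follows that $|uc|\le|uu^*|+16\,\omega(u^*)\le16\,\omega(u)$. So one of the two selected vertices $c'$ on $B$ has $|uc'|\le16\,\omega(u)$. As $c'$ is good, its column has length at most $\omega(u)+|uc'|/8\le3\,\omega(u)$. Walk from $u$ to $c'$ and then along this column.
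\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:round}]
Let $u,v$ be vertices of $B$ and let $\delta=d(u,v)$. Their distance inside $B$ is at least $\delta$, so it is enough to show $d_B(u,v)\le40\delta$.

Suppose first that one of them, say $v$, lies on $N$. Then $\omega(u)\le\delta$. By Lemma~\ref{lem:reach}, $u$ reaches a vertex $u'\in N$ along $B$ within length $19\delta$. Since $N$ is a shortest path, its part between $u'$ and $v$ has length at most $20\delta$. So $d_B(u,v)\le39\delta$.

Now suppose that neither lies on $N$. There are three cases.
\begin{itemize}
\item Both lie on $S$, or both lie on the same column. Then $d_B(u,v)\le2\delta$.
\item $u\in S$, and $v$ lies on the column of $c$ at distance $t$ from $c$. Then $\omega(u)\le\delta+\omega(c)-t$. Since $c$ is good, $t\le\delta+|uc|/8$. By~\eqref{eq:south}, $|uc|\le2(\delta+t)$. Hence $t\le5\delta/3$, and $d_B(u,v)\le|uc|+t\le7\delta$.
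\item They lie on the columns of two different vertices $c,c'$. These columns have total length at most $|cc'|/4$. So $\delta\ge|cc'|/2-|cc'|/4$, and $d_B(u,v)\le5|cc'|/4\le5\delta$.\qedhere
\end{itemize}
\end{proof}

\section{Light Spanners}\label{sec:light}

In this section we prove item~1 of Theorem~\ref{thm:light}. Most of the work concerns a single disk $D$ with outer cycle $C$.

List the vertices of $C$ in order as $x_0,\dots,x_m$, with $x_m=x_0$. An \emph{interval} is a set $[a,b]=\{a,\dots,b\}$ with $0\le a<b\le m$. Let $\ell[a,b]$ be the length of the boundary walk $x_a,\dots,x_b$.

\subsection{Savings as a Measure on Intervals}

Let $H$ be a subgraph of $D$ that contains $C$. Its \emph{saving} on an interval is
\[
g_H[a,b]=\ell[a,b]-d_H(x_a,x_b),
\]
and we set $g_H[a,b]=0$ when $b\le a$. The \emph{mass} of an interval is
\[
\mu_H[a,b]=g_H[a,b]-g_H[a+1,b]-g_H[a,b-1]+g_H[a+1,b-1].
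\]
By telescoping, $g_H(Q)=\sum_{I\subseteq Q}\mu_H(I)$ for every interval $Q$.

All masses are nonnegative. For $b=a+1$ the mass is $g_H[a,b]\ge0$. For $b\ge a+2$ it equals
\[
d_H(x_a,x_{b-1})+d_H(x_{a+1},x_b)-d_H(x_a,x_b)-d_H(x_{a+1},x_{b-1}).
\]
This is nonnegative because every $x_a$--$x_{b-1}$ path meets every $x_{a+1}$--$x_b$ path, so we may exchange their tails.

Write $g=g_D$ and $\mu=\mu_D$. Given a family $\cS$ of intervals, say that $I\subseteq Q$ is \emph{exposed in $Q$} if no $S\in\cS$ satisfies $I\subseteq S\subseteq Q$.

\begin{lemma}\label{lem:exposed}
Suppose that $H$ contains $C$ and a shortest $x_a$--$x_b$ path of $D$ for every $[a,b]\in\cS$. Then, for every interval $Q=[i,j]$, the error $d_H(x_i,x_j)-d_D(x_i,x_j)$ is at most the total $\mu$-mass of the intervals exposed in $Q$.
\end{lemma}

\begin{proof}
Let $S_1,\dots,S_r$ be the maximal members of $\cS$ contained in $Q$, ordered from left to right. The members that contain a given interval are consecutive in this order. Hence the total $\mu_H$-mass of the intervals contained in at least one $S_k$ is
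\[
\sum_{k=1}^r g_H(S_k)-\sum_{k=1}^{r-1}g_H(S_k\cap S_{k+1}).
\]
Since $\mu_H\ge0$, this expression is at most $g_H(Q)$.

We have $g_H(S_k)=g(S_k)$, and $g_H\le g$ everywhere. So the expression does not increase when we replace $g_H$ by $g$. It then becomes the $\mu$-mass of the intervals that are not exposed in $Q$. Thus $g(Q)-g_H(Q)$, which is the error, is at most the exposed mass.
\end{proof}

\subsection{Covering the Mass}

\begin{lemma}\label{lem:cover}
Let $\nu$ be a nonnegative measure on the sub-intervals of an interval $J$, with total mass $q\delta$, where $q\ge1$. There is a family of $O(q\log^2(2q))$ sub-intervals of $J$ such that the $\nu$-mass exposed in any interval $Q$ is at most $2\delta$, and is zero if $Q\supseteq J$.
\end{lemma}

\begin{proof}
We include $J$ in the family, which settles the case $Q\supseteq J$. Let $h=\lceil\log_2q\rceil$. Sort the intervals by left endpoint and cut the list into $2^h$ \emph{cells} of equal mass, splitting the mass of an interval where necessary. Each cell has mass at most $\delta$.

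For each dyadic block $X$ of cells, let $a_X$ be the smallest left endpoint in $X$. Sort the intervals of $X$ by right endpoint and cut them into \emph{groups} of mass $\delta/(h+1)$, the last group possibly being lighter. For each group, add $[a_X,b]$ to the family, where $b$ is the largest right endpoint in the group. There are $h+1$ levels of blocks, so we add at most $q(h+1)^2+2^{h+1}$ intervals.

Let $Q=[i,j]$. The cells whose left endpoints are all at least $i$ form a suffix of the list. At most one other cell contains sub-intervals of $Q$, and it contributes at most $\delta$.

The suffix is a union of at most $h+1$ dyadic blocks. In each of them, a group with $b\le j$ is covered by $[a_X,b]\subseteq Q$, and at most one other group contains sub-intervals of $Q$. So these blocks contribute at most $\delta$ in total.
\end{proof}

The next lemma treats all distance scales together, without paying for the number of scales.

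\begin{lemma}\label{lem:disk}
There is a subgraph $H$ with $C\subseteq H\subseteq D$ and $w(H)=O(\eps^{-1}\log^2\eps^{-1})\,|C|$ such that
\[
d_H(x_i,x_j)\le d_D(x_i,x_j)+34\eps\,\ell[i,j]\qquad\text{for all }i<j.
\]
\end{lemma}

\begin{proof}
Place the index $i$ at position $\ell[0,i]$ on the real line. A \emph{window of scale $s$} is a real interval $[k2^s,(k+2)2^s]$ with $k\in\mathbb Z$. We identify it with the set of indices that it contains. We process the windows that contain at least two indices in order of increasing scale, up to the first scale with $2^s\ge|C|$.

Initially all mass is \emph{unassigned}. When we process a window $J$ of scale $s$, let $\nu_J$ be the unassigned mass on the sub-intervals of $J$. If its total is less than $\delta=\eps2^s$, we do nothing. Otherwise we assign this mass to $J$ and add to $\cS$ the family that Lemma~\ref{lem:cover} gives for $\nu_J$ and $\delta$. Finally, $H$ consists of $C$ and a shortest path for each member of $\cS$.

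\emph{Weight.} The total of $\nu_J$ is at most $g(J)\le2^{s+1}$, so $q\le2/\eps$ in Lemma~\ref{lem:cover}. Each path added for $J$ has length at most $2^{s+1}$. So these paths weigh $O(\eps^{-1}\log^2\eps^{-1})$ times the mass assigned to $J$. Mass is assigned at most once, and the total mass is $g[0,m]=|C|$.

\emph{Error.} Let $Q=[i,j]$, and choose $s$ with $2^{s-1}<\ell[i,j]\le2^s$. Some window of scale $s$ contains $Q$. So, after scale $s$ has been processed, the unassigned mass inside $Q$ is less than $\eps2^s$.

Mass assigned to a window of scale $s'\le s$ can be exposed in $Q$ only if that window contains $i$ or $j$ in its interior. There are at most four such windows at each scale, and each contributes at most $2\eps2^{s'}$. In total, the exposed mass is at most $17\eps2^s\le34\eps\,\ell[i,j]$. Now apply Lemma~\ref{lem:exposed}.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:light}, Item 1}

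Let $T$ be a $2$-approximate Steiner tree of the terminals, and let $M$ be given by Theorem~\ref{thm:round}. In each face $f$, apply Lemma~\ref{lem:disk} twice, with $x_0$ at two antipodal points of $C_f$; we subdivide a boundary edge for this purpose if necessary. Let $H$ be the union of all the resulting subgraphs. Its weight is $O(\eps^{-1}\log^2\eps^{-1})\,w(T)$.

The shorter arc between two corners $x,y$ of $f$ is an interval in at least one of the two applications. By roundness,
\[
d_H(x,y)\le d_{D_f}(x,y)+34\eps\,d_{C_f}(x,y)\le(1+1360\eps)\,d_{D_f}(x,y).
\]
A shortest path between two terminals splits, at the vertices of $M$, into edges of $M$ and paths between two corners of one disk. Hence $H$ has stretch at most $1+1360\eps$. Rescaling $\eps$ completes the proof. \qed

\section{Approximation Schemes}\label{sec:ptas}

In this section we prove Theorem~\ref{thm:ptas}, treating Subset TSP and Steiner Tree together. We obtain ratio $1+O(\eps)$, and the theorem follows by rescaling $\eps$. We regard a tour as a connected multigraph that contains the terminals and has only even degrees.

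\subsection{Preprocessing}

Let $W$ be the weight of a $2$-approximate Steiner tree, so that $W/2\le\OPT\le2W$ for both problems. Delete the edges heavier than $2W$. Replace every other edge $e$ by a path of $\lceil w(e)n/(\eps W)\rceil$ unit edges. An optimal solution uses $O(n)$ edges, counted with multiplicity, so this rounding costs a factor $1+O(\eps)$.

From now on $G$ is connected and unweighted, and $n$ denotes its new number of vertices, which is polynomial in the old one and in $1/\eps$. In particular, $\OPT\le2n$. We apply Theorem~\ref{thm:round} to a $2$-approximate Steiner tree. The resulting graph $M$ contains all terminals, and
\begin{equation}\label{eq:perimeter}
\textstyle\sum_f|C_f|=2|E(M)|\le16\,\OPT.
\end{equation}

For Steiner Tree we also use the following result.

\begin{theorem}[Pilipczuk, Pilipczuk, Sankowski and van Leeuwen~\cite{PPSV18}]\label{thm:ppsv}
Let $D$ be an edge-weighted plane graph with a face bounded by a simple cycle $C$. In time polynomial in $|D|$ and $1/\eps$ one can find a subgraph of weight $\poly(1/\eps)\,|C|$ with the following property. For every set of pairs of vertices of $C$, the subgraph contains a forest connecting each pair whose weight exceeds that of an optimal such forest in $D$ by at most $\eps|C|$.
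\end{theorem}

For Steiner Tree, we replace each $D_f$ by the union of $C_f$ and this subgraph, keeping only the component of $C_f$. By~\eqref{eq:perimeter}, the optimum grows by a factor $1+O(\eps)$. The faces remain $40$-round, since distances only increase. From now on, $G$, $D_f$ and $\OPT$ refer to the smaller graph.

Set $R_f=D_f$ for Steiner Tree and $R_f=C_f$ for Subset TSP. In both cases $R_f$ is connected and has at most $\poly(1/\eps)\,|C_f|$ vertices.

For a vertex $v$ of $D_f$, let its \emph{foot} $\phi(v)$ be a nearest corner, and let $h(v)=d_{D_f}(v,\phi(v))$ be its \emph{height}. A corner is its own foot.

\subsection{Hubs}

We view each $C_f$ as a circle. An \emph{arc} is a subpath of it with at least one edge, or the whole circle. The \emph{ply} of a family of arcs is the largest number of its members that share a point. Families may contain repeated members.

\begin{lemma}\label{lem:peel}
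Let $\cA$ be a finite family of arcs of total length $\Sigma$, and let $L\ge1$ be an integer. In polynomial time we can split $\cA$ into \emph{kept} arcs, of ply at most $2L$, and \emph{discarded} arcs, so that the following hold.
\begin{enumerate}
\item The union of the discarded arcs has length at most $\Sigma/L$.
\item Suppose that, for some $c\ge1$ and every arc $I$, the members of $\cA$ contained in $I$ have total length at most $c|I|$. Then the discarded arcs have total length at most $e^{-L/c}\,\Sigma$.
\end{enumerate}
\end{lemma}

\begin{proof}
We perform $L$ rounds. In each round we take an inclusion-minimal subfamily of the remaining arcs that has the same union as all the remaining arcs. We keep this subfamily and remove it. The arcs that remain at the end are discarded.

The subfamily of one round has ply at most $2$. Indeed, among its members through a point, the two that reach farthest in the two directions cover all the others. The subfamily of each round covers all the discarded arcs, which proves item~1.

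For item~2, let $U$ be the union of the arcs remaining before some round. Each of them lies in a component of $U$, so their total length is at most $c|U|$. The round removes arcs of total length at least $|U|$. So it multiplies the remaining total length by at most $1-1/c$.
\end{proof}

Fix a face $f$. For each $i\in\{0,\dots,\lceil\log_2 2n\rceil\}$, choose a maximal set of vertices of $R_f$ at pairwise distance more than $\eps2^i$ in $R_f$. Each chosen vertex $v$ gives a \emph{candidate} $(v,i)$, located at $v$. Its \emph{zone} is the arc of points within distance $240\cdot2^i$ of $\phi(v)$ along $C_f$.

Since $R_f$ is connected, there are at most $1+2|V(R_f)|/(\eps2^i)$ candidates of scale $i$. Each of their zones has length at most $\min\{|C_f|,\,480\cdot2^i\}$. So all zones together have length at most $\poly(1/\eps)\log n\cdot|C_f|$.

Apply Lemma~\ref{lem:peel} to the zones, with a sufficiently large $L=\poly(1/\eps)\log n$. The candidates whose zones are kept are the \emph{hubs} of $f$. They have two properties.
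\begin{itemize}
\item[(H1)] Every corner lies in the zones of at most $\poly(1/\eps)\log n$ hubs.
\item[(H2)] The zones of the candidates that are not hubs have a union of length at most $\eps|C_f|$.
\end{itemize}

The \emph{hub graph} $\Gamma$ consists of $M$, a new vertex for each hub, and the following edges in each face $f$:
\begin{itemize}
\item an edge from each hub to each corner in its zone, that is, to the corresponding vertex of $M$;
\item an edge between any two hubs whose zones share a corner.
\end{itemize}
The weight of such an edge is the distance in $D_f$ between the locations of its ends. Thus every solution in $\Gamma$ gives a solution in $G$ of no larger cost.

\subsection{A Sparse Near-Optimal Solution}

The goal of this subsection is the following structure theorem.

\begin{theorem}\label{thm:structure}
The graph $\Gamma$ contains a solution of cost $(1+O(\eps))\OPT$ such that every corner lies in the zones of only $O(\log\eps^{-1})$ of the hubs that the solution uses.
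\end{theorem}

Fix an optimal solution in $G$. We split its part outside $M$ into directed paths called \emph{links}, each lying in one disk. Every link $\sigma$ gets a \emph{size} $\rho(\sigma)\ge1$.

\paragraph{Links of a Tour.}
Split the closed walk at every visit to a vertex of $M$. Each piece that is not an edge of $M$ is a link between two corners of a face. Its size is its length.

\paragraph{Links of a Tree.}
Root the tree at a terminal and direct its edges toward the root. Its leaves are terminals, so they lie on $M$. Split the tree at the vertices of $M$ and at the vertices outside $M$ that have at least two children. The latter are the \emph{branch nodes}, and the pieces outside $M$ are the links. By inserting links of length zero, we make every branch node the head of exactly two links. It is also the tail of exactly one link.

The \emph{depth} of a link is its length if its tail is a corner. Otherwise it is its length plus the larger of the depths of the two links entering its tail. Of the two links entering a branch node $v$, call a deeper one \emph{heavy} and the other \emph{light}. Let $\tau(v)$ be the depth of the light link.

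Let $B_v$ consist of the light link entering $v$ and, recursively, all links entering a branch node that is the tail of a link of $B_v$. This is a tree whose leaves are corners, all within distance $\tau(v)$ of $v$. In particular, $1\le h(v)\le\tau(v)$.

The \emph{tooth} of $v$ is the path in $B_v$ that descends from $v$ along the light link and then along heavy links until it reaches a corner. Its length is $\tau(v)$, and different teeth share no link. Put $\tau(v)=0$ for a corner $v$. A link $\sigma$ with tail $v$ has size $\rho(\sigma)=\max\{|\sigma|,\tau(v)\}$.

\paragraph{Zones of Links.}
In both problems, a link $\sigma$ with tail $v$ satisfies $v\in V(R_f)$ and $|\sigma|,h(v)\le\rho(\sigma)\le2n$. Let $i=\lceil\log_2\rho(\sigma)\rceil$. Choose a candidate $q_\sigma=(v',i)$ with $d_{D_f}(v,v')\le\eps2^i\le2\eps\rho(\sigma)$, and let $A_\sigma$ be its zone. Then $|A_\sigma|\le960\rho(\sigma)$. Moreover,
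\begin{equation}\label{eq:zone}
\text{$A_\sigma$ contains the foot of every vertex $u$ with $d_{D_f}(u,v)\le\rho(\sigma)$.}
\end{equation}
Indeed, both $u$ and $v'$ have height at most $2\cdot2^i$, and they are within distance $2\cdot2^i$ of each other. So their feet are within distance $6\cdot2^i$ in $D_f$, and within distance $240\cdot2^i$ along $C_f$ by roundness.

\begin{lemma}[Packing]\label{lem:packing}
For every face $f$ and every arc $I$ of $C_f$, the links $\sigma$ of $f$ with $A_\sigma\subseteq I$ have total size at most $6|I|$.
\end{lemma}

\begin{proof}
Let $X$ be the set of these links. We may assume that $X$ is not empty.

\emph{Tours.} By~\eqref{eq:zone}, both ends of each link in $X$ lie in $I$. For each such link, choose a path in $I$ between its ends. Delete the links of $X$. Add an edge of $I$ once if it lies on an odd number of the chosen paths, and twice otherwise. The result is connected, has even degrees and contains all terminals. By optimality, the links of $X$ have total length at most $2|I|$.

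\emph{Trees.} Suppose first that $I=C_f$. We could replace all links of $f$ by $C_f$, so their total length is at most $|C_f|$. Since the teeth are disjoint, their total size is at most $2|C_f|$.

Now let $I\ne C_f$. Then no zone of a link in $X$ is the whole circle, so $\rho(\sigma)\le|A_\sigma|\le|I|$ for all $\sigma\in X$. Let $Y$ be the set of branch nodes that are tails of links in $X$. We make two exchanges, each starting from the optimal tree.

For the first exchange, assume that $Y\ne\emptyset$. Delete $B_v$ for every $v\in Y$, and add $I$. Going from a terminal toward the root, we can enter the deleted part only at a leaf of some $B_v$, and that leaf lies in $I$ by~\eqref{eq:zone}. So every terminal is still connected to the root or to $I$. Choose $v\in Y$ with no proper ancestor in $Y$. Its path to the root is intact, so restoring its tooth connects $I$ to the root. The deleted part contains the teeth of all nodes in $Y$. By optimality,
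\[
\sum_{v\in Y}\tau(v)\le|I|+|I|=2|I|.
\]

For the second exchange, delete the links of $X$, add $I$, and join each $v\in Y$ to its foot by a path of length $h(v)\le\tau(v)$. By~\eqref{eq:zone}, the tail of every deleted link is now connected to $I$. So again every terminal is connected to the root or to $I$. Restore one deleted link that has no deleted link above it. This connects $I$ to the root. By optimality,
\[
\sum_{\sigma\in X}|\sigma|\le|I|+\sum_{v\in Y}\tau(v)+|I|\le4|I|.
\]
Adding the two bounds proves the lemma.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:structure}]
Fix a face $f$. By Lemma~\ref{lem:packing}, its links have total size at most $6|C_f|$. Applying the same lemma to $I=A_\sigma$ gives $\rho(\sigma)\le6|A_\sigma|$. Since $|A_\sigma|\le960\rho(\sigma)$, the family of zones $A_\sigma$, with one member for each link, satisfies the hypothesis of Lemma~\ref{lem:peel}(2) with $c=5760$. Apply Lemma~\ref{lem:peel} to this family with $L=\lceil c\ln(1/\eps)\rceil$.

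Call a link $\sigma$ \emph{bad} if $A_\sigma$ is discarded, or if $q_\sigma$ is not a hub. The links of the first kind have total size at most $6\eps c|C_f|$. The links of the second kind have total size at most $6\eps|C_f|$, by (H2) and Lemma~\ref{lem:packing} applied to each component of the union of their zones. Hence
\begin{equation}\label{eq:bad}
\sum_{\sigma\text{ bad}}\rho(\sigma)=O(\eps)\,|C_f|.
\end{equation}
The zones of the other links have ply at most $2L=O(\log\eps^{-1})$.

We map each end $v$ of a link to a vertex $\bar v$ of $\Gamma$. If $v$ is a corner, let $\bar v=v$. If $v$ is a branch node and $\sigma$ is the link leaving it, let $\bar v=\phi(v)$ when $\sigma$ is bad, and $\bar v=q_\sigma$ otherwise. The distance $e(v)$ from $v$ to the location of $\bar v$ is at most $\rho(\sigma)$ in the first case and at most $2\eps\rho(\sigma)$ in the second. For a corner, $e(v)=0$. In all cases, $\bar v$ is either the corner $\phi(v)$ or a hub whose zone contains $\phi(v)$.

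Now we replace each link $\sigma$, with tail $v$ and head $p$, by a walk from $\bar v$ to $\bar p$ in $\Gamma$. Recall from~\eqref{eq:zone} that $A_\sigma$ contains both $\phi(v)$ and $\phi(p)$.
\begin{itemize}
\item If $\sigma$ is not bad, use the walk $\bar v,\,q_\sigma,\,\bar p$, omitting repetitions. Its edges exist in $\Gamma$, and its cost is at most $|\sigma|+4\eps\rho(\sigma)+e(p)$.
\item If $\sigma$ is bad, walk along $A_\sigma$ from $\bar v=\phi(v)$ to $\phi(p)$, and then step to $\bar p$ if it is a hub. The cost is at most $|A_\sigma|+h(p)+e(p)=O(\rho(\sigma))+e(p)$.
\end{itemize}
Together with the edges of $M$ that the optimum uses, these walks form a closed walk through all terminals in the case of a tour. In the case of a tree they form a connected subgraph containing all terminals.

Each branch node is the head of two links. So the cost increases in the face $f$ by at most
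\[
O(\eps)\sum_\sigma\rho(\sigma)+O(1)\sum_{\sigma\text{ bad}}\rho(\sigma)=O(\eps)\,|C_f|,
\]
by~\eqref{eq:bad}. By~\eqref{eq:perimeter}, the total increase is $O(\eps)\OPT$. The only hubs used are the $q_\sigma$ of links that are not bad, and their zones have ply $O(\log\eps^{-1})$.
\end{proof}

\subsection{A Tree Decomposition of the Hub Graph}

\begin{lemma}\label{lem:td}
Let $k\ge1$ be an integer. In polynomial time we can find a set $Z$ of at most $|E(M)|/k$ edges of $M$, and a tree decomposition of the contracted graph $\Gamma/Z$, with the following property. Each bag consists of $O(k)$ vertices of $M/Z$, together with hubs whose zones contain one of $O(k)$ corners associated with the bag.
\end{lemma}

\begin{proof}
Fix a face $f_0$ of $M$. The \emph{level} of a face is its distance from $f_0$ in the dual graph. For $j\in\{0,\dots,k-1\}$, consider the edges that separate levels $i$ and $i+1$ for some $i\equiv j\pmod k$. These $k$ sets are disjoint, and we let $Z$ be a smallest one.

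A \emph{slab} is a component of the dual graph after the edges of $Z$ are deleted. Its faces lie in at most $k$ consecutive levels. For a slab $S$, let $M_S$ be the subgraph of $M$ formed by the boundaries of the faces in $S$. It is connected, and each face in $S$ is a face of $M_S$ with the same corners. Let $\Gamma_S$ consist of $M_S$ and the hubs of the faces in $S$, with their edges. The graph $\Gamma$ is the union of the graphs $\Gamma_S$.

\emph{One slab.} Put a new vertex in each face of $M_S$, and join it by a \emph{spoke} to each corner of that face. All faces of the resulting plane multigraph are triangles. Let $o$ be the new vertex in the face of $M_S$ that contains $f_0$.

Follow a shortest dual path from a face in $S$ to $f_0$. Within $k$ steps it reaches $f_0$ or leaves $S$. Once it has left $S$, it visits only lower levels and crosses no further edge of $M_S$. So it is then in the face of $o$. Therefore a breadth-first tree $\mathcal B$ rooted at $o$ has depth at most $2k+2$.

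The duals of the edges outside $\mathcal B$ form a spanning tree $\mathcal T$ on the triangles. For a triangle $\Delta$, let $P(\Delta)$ be the union of its boundary and the paths in $\mathcal B$ from its vertices to $o$. It has $O(k)$ vertices and edges.

As in~\cite{Eppstein99}, for every vertex or edge $x$, the triangles $\Delta$ with $x\in P(\Delta)$ form a subtree of $\mathcal T$. If $x$ is a vertex, these are the triangles incident to the subtree of $\mathcal B$ below $x$. A walk around that subtree visits all of them, and the only edge of $\mathcal B$ that it crosses, once, is the parent edge of $x$. If $x$ is an edge of $\mathcal B$, they are the same triangles as for its lower endpoint. If $x$ is any other edge, they are the two triangles incident to $x$.

The bag of $\Delta$ contains the vertices of $M_S$ in $P(\Delta)$. It also contains each hub whose zone includes a corner whose spoke is in $P(\Delta)$. A zone consists of consecutive corners, and the spokes of two consecutive corners lie on a common triangle. So the bags containing a given hub also form a subtree.

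An edge of $M_S$ is covered by the bag of an incident triangle. An edge at a hub arises from a corner in its zone, and it is covered by the bag of a triangle at the spoke of that corner. So we have a tree decomposition of $\Gamma_S$.

\emph{All slabs.} The slabs correspond to the faces of the plane graph formed by $Z$. We use two standard facts about plane graphs. The boundary of a face meets each component in a connected subgraph, and the incidence graph between faces and components is a tree.

By the first fact, replacing each vertex by its image in $\Gamma/Z$ turns our decomposition of $\Gamma_S$ into a tree decomposition of the image of $\Gamma_S$. The images of different slabs share only contracted components of $Z$. For each such component $z$, create a bag $\{z\}$ and join it to one bag containing $z$ in each incident slab. By the second fact, the result is a tree decomposition of $\Gamma/Z$.
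\end{proof}

\subsection{Proof of Theorem~\ref{thm:ptas}}

Apply Lemma~\ref{lem:td} with $k=\lceil1/\eps\rceil$. By~\eqref{eq:perimeter}, $|Z|=O(\eps)\OPT$. A vertex of $\Gamma/Z$ is a terminal if it is the image of one.

By (H1), every bag has size at most $b=\poly(1/\eps)\log n$. By Theorem~\ref{thm:structure}, $\Gamma/Z$ contains a solution of cost $(1+O(\eps))\OPT$ that uses at most
\[
r=O(\eps^{-1}\log\eps^{-1})
\]
vertices of each bag. For a tour, we may assume that each edge is used at most twice.

We run the standard dynamic program for connectivity problems on a nice tree decomposition (see~\cite[Chapter~7]{CFK15}). A state lists the used vertices of a bag and their partition into connected components. For a tour it also lists the parities of their degrees. We keep only the states with at most $r$ used vertices. The program then finds a cheapest solution that uses at most $r$ vertices of each bag, and it takes time $(br)^{O(r)}n^{O(1)}$.

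To undo the contraction, add every component of $Z$ that the solution visits. For a tour, use each edge of such a component once or twice so that all degrees become even. This is possible because the component contains an even number of vertices of odd degree. The extra cost is at most $2|Z|$. Replacing the edges at hubs by paths gives a solution in $G$ of cost $(1+O(\eps))\OPT$.

Finally, $(br)^{O(r)}=2^{O(r\log r)}(\log n)^{O(r)}$. If $\log n\le r^2$, the second factor is $2^{O(r\log r)}$. Otherwise $r<\sqrt{\log n}$, and the second factor is $n^{o(1)}$. So the running time is
\[
2^{O(r\log r)}\,n^{O(1)}=2^{O(\eps^{-1}\log^2\eps^{-1})}\,n^{O(1)}.
\]
This completes the proof. \qed

\section{Lower Bounds}

\subsection{Lightness}

We prove item~2 of Theorem~\ref{thm:light}. It suffices to consider spanners that are subgraphs.

\paragraph{Construction.}
Let $L=\ln(1/\eps)$ and $N=\lceil5\eps^{-3/2}\rceil$. In the plane with coordinates $(X,z)$, the terminals are the points $(i/N,0)$ and $(i/N,1)$ for $i=1,\dots,N$. Draw the $N^2$ segments from bottom terminals to top terminals, and a horizontal path through each row of terminals. Put a vertex at every crossing. Define
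\[
\omega(z)=\begin{cases}3&\text{if }z<\eps,\\[2pt] 3+\dfrac1{Lz}&\text{if }z\ge\eps,\end{cases}
\qquad\text{so that }\int_0^1\omega(z)\,dz=4.
\]
An edge of slope $\sigma=dX/dz\in[-1,1]$ between heights $z_1<z_2$ has weight $\int_{z_1}^{z_2}(\omega(z)+\sigma^2)\,dz$. A horizontal edge weighs three times its Euclidean length.

The two horizontal paths and one vertical segment connect the terminals at cost at most $10$. So we must show that every subset $(1+\eps)$-spanner $H$ has weight $\Omega(L/\eps)$.

\paragraph{One Pair of Terminals.}
Fix terminals $(x,0)$ and $(x+s,1)$. The segment between them has weight $4+s^2\le5$. So $H$ connects them by a path $P$ of weight $4+s^2+E$, with $E\le5\eps$.

The function
\[
\psi(X,z)=\int_0^z\omega+2sX-s^2z
\]
increases by $4+s^2$ along $P$. Hence $E$ is the sum, over the edges of $P$, of the weight minus the increase of $\psi$. The contributions are as follows.
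\begin{itemize}
\item Going up with slope $\sigma$ contributes $(\sigma-s)^2$ per unit of height.
\item Going down contributes $2\omega+(\sigma+s)^2-2s^2\ge4$ per unit of height.
\item Going horizontally contributes at least $1$ per unit of length.
\end{itemize}

Let $u=X-x-sz$ be the horizontal deviation from the segment. For almost every $z$, the path $P$ first reaches height $z$ in the interior of an edge. Let $\sigma(z)$ be the slope of that edge, let $u(z)$ be the deviation at that point, and put $v(z)=\int_0^z(\sigma(t)-s)\,dt$. By the first item, $\int_0^1v'(z)^2\,dz\le E$.

The difference $u(z)-v(z)$ arises from horizontal moves, from descents, and from climbing back after descents. On a non-horizontal edge, $u$ changes by at most $2$ per unit of height. By the last two items, it follows that $|u(z)-v(z)|\le E$.

Hardy's inequality~\cite{HLP52} states that $\int_0^1v^2/z^2\,dz\le4\int_0^1v'^2\,dz$. Therefore
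\begin{equation}\label{eq:hardy}
\int_\eps^1\Bigl((\sigma(z)-s)^2+\frac{u(z)^2}{z^2}\Bigr)dz\le E+8E+\frac{2E^2}{\eps}\le95\eps.
\end{equation}

\paragraph{Averaging over All Pairs.}
Fix a height $z\in[\eps,1]$ that is not the height of a vertex. Let $n(z)\ge1$ be the number of edges of $H$ that cross it. Suppose that $n(z)\le\eps^{-2}$, and put $\theta=1/(18\,n(z)\,z)$. By the choice of $N$, we have $Nz\sqrt\theta\ge1$.

Consider the pairs whose path first reaches height $z$ on a given edge, and for which the integrand in~\eqref{eq:hardy} is less than $\theta$. For these pairs, $s$ lies in an interval of length $2\sqrt\theta$. Given $s$, the value $x$ lies in an interval of length $2z\sqrt\theta$. So the number of such pairs is at most
\[
(2N\sqrt\theta+1)(2Nz\sqrt\theta+1)\le9N^2z\theta=\frac{N^2}{2n(z)}.
\]
Hence the integrand is at least $\theta$ for at least half of the $N^2$ pairs. Whether or not $n(z)\le\eps^{-2}$, its average over all pairs is therefore at least $\frac1{36z}\bigl(\frac1{n(z)}-\eps^2\bigr)$.

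Averaging~\eqref{eq:hardy} over the pairs gives
\[
\int_\eps^1\frac{dz}{n(z)\,z}\le36\cdot95\,\eps+\eps^2L=O(\eps).
\]
On the other hand, $w(H)\ge\frac1L\int_\eps^1\frac{n(z)}{z}\,dz$. By the Cauchy--Schwarz inequality,
\[
L^2=\Bigl(\int_\eps^1\frac{dz}z\Bigr)^2\le\int_\eps^1\frac{dz}{n(z)\,z}\cdot\int_\eps^1\frac{n(z)}{z}\,dz\le O(\eps)\cdot L\,w(H).
\]
Thus $w(H)=\Omega(L/\eps)$. \qed

\subsection{Running Time}\label{sec:lb-time}

The lower bounds that complement Theorem~\ref{thm:ptas} follow from earlier work. Marx~\cite{Marx07} proved that, under ETH, TSP in planar graphs has no approximation scheme with running time $2^{O((1/\eps)^{1-\delta})}n^{O(1)}$ for any $\delta>0$.

Kisfaludi-Bak, Nederlof and W\k{e}grzycki~\cite{KNW21} proved that, under Gap-ETH, neither Euclidean TSP nor Rectilinear Steiner Tree in the plane has a scheme with running time $2^{o(1/\eps)}n^{O(1)}$. The first problem is Subset TSP on the arrangement of all segments between the input points. The second is Steiner Tree on the Hanan grid. Both graphs are planar and have polynomial size. So, under Gap-ETH, the exponent in Theorem~\ref{thm:ptas} is optimal for Subset TSP and Steiner Tree up to a factor $O(\log^2\eps^{-1})$.

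\end{document}
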